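# Non-uniqueness for the two-dimensional Zakharov–Kuznetsov equation below $H^{-1/4}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s<-1/4$ we construct a dense set of data in $H^s(\mathbb R^2)$ from each of which the Zakharov–Kuznetsov equation has a continuum of solutions. All of them are bounded, classical, and strong limits in $C_tH^s$ of smooth solutions. Together with Kinoshita's theorem, this shows that the well-posedness threshold is exactly $-1/4$, although the scaling exponent is $-1$.

## 1. Introduction

We consider real solutions of
$$\partial_tu+\partial_{x_1}\Delta u=\partial_{x_1}(u^2),\qquad x\in\mathbb R^2. \tag{ZK}$$

Faminskii [F] proved global well-posedness in $H^k$, $k=1,2,\dots$. Local well-posedness in $H^s$ was proved for $s>3/4$ by Linares and Pastor [LP], and for $s>1/2$ by Grünrock and Herr [GH] and by Molinet and Pilod [MP]. Grünrock and Herr pointed to the gap between their result and the scaling exponent $-1$.

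The best local result is due to Kinoshita [Ki]: (ZK) is locally well-posed for $s>-1/4$, and the solution map is not $C^2$ for $s<-1/4$. Global well-posedness is known for $s>-1/13$ [SWZ].

Failure of $C^2$ dependence rules out Picard iteration, but not well-posedness. For KdV, iteration fails below $H^{-3/4}$ [CCT], yet the flow extends continuously to $H^{-1}$ [KV]. We show that (ZK) has no such extension below $-1/4$.

**Theorem.** Let $s<-1/4$. There exist

- a bounded $f\in C^\infty\cap H^s$, with $\|f\|_{H^s}$ as small as desired,
- functions $f_m\in C_c^\infty$ with $f_m\to f$ in $H^s$, and
- for each $\zeta\in\mathbb C$ with $|\zeta|\le1$, functions $\psi_m^\zeta\in C_c^\infty$ tending to $0$ in the Schwartz space,

with the following property. For every $u_0\in C_c^\infty$ there is $T\in(0,1]$, with $T=1$ if $u_0=0$, such that:

1. The smooth solutions $u_m^\zeta$ of (ZK) with data $u_0+f_m+\psi_m^\zeta$ converge along a subsequence in $C([0,T];H^s)$. The limit $u^\zeta$ is a bounded classical solution with $u^\zeta(0)=u_0+f$.
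2. If $\zeta\ne\zeta'$, then $u^\zeta$ and $u^{\zeta'}$ do not agree on any interval $[0,T']$, $T'>0$.

Since $f+C_c^\infty$ is dense in $H^s$, we obtain:

**Corollary.** Let $s<-1/4$ and $T>0$. On no nonempty open subset of $H^s$ does the solution map for $C_c^\infty$ data have a continuous extension, even as a map into $\mathcal D'((0,T)\times\mathbb R^2)$.

To our knowledge, neither non-uniqueness nor discontinuity was known for any $s>-1$. The endpoint $s=-1/4$ is not decided here.

### The mechanism

There are resonant triads whose three group velocities are collinear. This is the degeneracy that limits the estimates of [Ki]. Take a *pump* wave in such a triad, with frequency $N$ and amplitude slightly above $N^{-1}$, on a rectangle of size about $N^2\times N^{1/2}$. It amplifies a small *signal* by a factor $\exp(N^\kappa)$, while its $H^s$ norm is only about $N^{s+1/4}$.

We place infinitely many pumps far apart, with frequencies $N_n\to\infty$. A tiny auxiliary wave converts the output of pump $n$ into a fast *courier*. The courier travels towards pump $n-1$, where a second auxiliary wave converts it into the next signal. The travel times are summable, so a signal can arrive from infinite frequency in arbitrarily short time.

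The idea that errors can descend from infinite frequency goes back to Lorenz [Lo]. For cascade constructions for Navier–Stokes and its models, see [T, CP, CDP, HQSZ]. Non-uniqueness of weak solutions of periodic dispersive equations is proved by other means in [C, GMPR]. Our tools are parametric three-wave amplification [KRB], nonlinear geometric optics [JMR], and Kato's monotone weights [Ka].

## 2. Parameters and frequencies

By the linear change of variables of [GH] and a rescaling of $u$, we may consider
$$\partial_tu+\mathcal Lu=D(u^2),\qquad \mathcal L=\partial_1^3+\partial_2^3,\quad D=\partial_1+\partial_2 .$$
For vectors in $\mathbb R^2$ put
$$\langle K,K',K''\rangle=K_1K_1'K_1''+K_2K_2'K_2'',\qquad \phi(K)=\langle K,K,K\rangle,$$
$$\xi_K=K_1+K_2,\qquad V_K=-3(K_1^2,K_2^2).$$
The free wave $e^{i(K\cdot x+\phi(K)t)}$ has group velocity $V_K$. We write $\bar x=x_1+x_2$. Time always lies in $[0,1]$.

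It suffices to treat $-1/2<s<-1/4$. Set
$$\varepsilon=\frac{-1/4-s}{100},\qquad c=\frac{\varepsilon}{100},\qquad\kappa=\frac c{100},\qquad\nu=\frac{\kappa c}{10},\qquad N_{n+1}=N_n^{1+c},$$
with $N_0$ large. At *level* $n\ge1$ we write $N=N_n$, $\lambda=N_{n-1}$, and
$$\begin{gathered}
M=N^{1+2c},\quad F=N^{-\nu},\quad X=M^2F,\quad \rho=N^\nu M^2,\quad J=\lfloor N^{2\kappa}\rfloor,\\
L=N^{2-3\nu},\quad w=N^{1/2+2\varepsilon},\quad h=N^{1/2+\varepsilon},\quad \ell=\lambda^{2-2\nu},\quad \mu=N^{-3/4},\quad\eta=N^{-\nu/4},\\
\delta=\exp(-\lambda^\kappa),\qquad \sigma'=\lambda\ell wM^{-3}\delta^3,\qquad \sigma=\sigma'_+ .
\end{gathered}$$
A mark $\pm$ refers to level $n\pm1$. Level $n$ will receive a signal of size $\sigma$, amplify it to size $\delta$, and deliver a signal of size $\sigma'$. Note that $\log(1/\sigma)=3N^\kappa+O(\log N)$, so $\sigma$ is smaller than any fixed power of $\delta$.

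Implicit constants are independent of $n$ and $N_0$. We write $a\ll b$ or $a=o(b)$ when $|a|/b$ is bounded by a fixed negative power of $N$. For example,
$$J^{21}\ll N/\lambda\ll M/N,\qquad \rho_-+MN\ll X,\qquad \rho\ll M_+N_+F_+ .$$

### The amplifying triad

For small $\tau>0$ define $\alpha,\beta>0$ by $\alpha^3=(1+2\tau)(2+\tau)(1-\tau)$ and $\beta^3=\tau(1+\tau)$. Put
$$\mathbf d=(\alpha,-\beta(1+2\tau)),\qquad \mathbf g=(\alpha\tau,\beta(2+\tau)),\qquad \mathbf p=\mathbf d+\mathbf g .$$
Direct calculation gives $\phi(\mathbf p)=\phi(\mathbf d)+\phi(\mathbf g)$ and
$$V_{\mathbf d}-V_{\mathbf p}=3\tau(2+\tau)(\alpha^2,-3\beta^2),\qquad V_{\mathbf g}-V_{\mathbf p}=3(1+2\tau)(\alpha^2,-3\beta^2).\tag{1}$$
The quantities
$$\phi(\mathbf d)=2+O(\tau),\quad \phi(\mathbf g)=8\tau+20\tau^2+O(\tau^3),\quad\langle\mathbf d,\mathbf g,\mathbf g\rangle=-4\tau-14\tau^2+O(\tau^3)\tag{2}$$
are linearly independent integer polynomials in $\tau$ of degree at most $6$.

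For small $\tau$, the numbers $\xi_{\mathbf d},\xi_{\mathbf g}$ are positive, and $\langle K,K,\mathbf d\rangle\ne0$ for $K=\mathbf d,\mathbf g,\mathbf p$. The slope $\varrho=-\mathbf d_2/\mathbf d_1>0$ has positive derivative. Fix such a small $\tau_\infty$ that is algebraic of degree $7$, and put $\tau_n=\tau_\infty+\sum_{l>n}N_l^{-2c}$. At level $n$ define
$$(d,g,p)=N(\mathbf d,\mathbf g,\mathbf p)(\tau_n),\qquad d'=d_-=\lambda\mathbf d(\tau_{n-1}).$$

By (1), $V_d-V_p=c_d\mathbf e$ and $V_g-V_p=c_g\mathbf e$, where $c_d,c_g\sim N^2$ are positive and $\mathbf e$ is a unit vector with $\mathbf e\cdot d\sim N$. We choose the unit normal $\mathbf n$ to $\mathbf e$ with both components positive. They are $\sim1$.

### The courier

**Lemma 1.** There is $k$ with positive components $k_1,k_2\sim M$ such that
$$\langle k,k,d\rangle=\langle k,d,d\rangle,\qquad\langle k,k,d'\rangle=\langle k,d',d'\rangle.\tag{3}$$

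*Proof.* Write $d=d_1(1,-\varrho)$, $d'=d_1'(1,-\varrho')$ and $k=k_1(1,\varkappa)$. Then $0<\varrho'-\varrho\sim N/M$, and (3) becomes
$$k_1(1-\varrho\varkappa^2)=d_1(1+\varrho^2\varkappa),\qquad k_1(1-\varrho'\varkappa^2)=d_1'(1+\varrho'^2\varkappa).$$
By the intermediate value theorem, some $\varkappa\in(0,\varrho'^{-1/2})$ satisfies
$$\frac{1-\varrho'\varkappa^2}{1-\varrho\varkappa^2}=\frac{d_1'(1+\varrho'^2\varkappa)}{d_1(1+\varrho^2\varkappa)} .$$
The right side is $o(1)$. Hence $\varkappa\sim1$ and $1-\varrho\varkappa^2\sim\varrho'-\varrho$, which gives $k_1\sim M$. ∎

Put $r=k-d$ and $r'=k-d'$. We call $p,g,d,r,k,r',d'$ the *beams*. They form three *triads*
$$p=d+g,\qquad k=r+d,\qquad k=r'+d',$$
and $\phi$ is additive on each.

We identify the beams with elements of $\mathbb Z^4$, using $k,d,p,d'$ as the standard basis. For $q\in\mathbb Z^4$ let $|q|$ be the maximum norm, and set
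$$K_q=q_1k+q_2d+q_3p+q_4d',\qquad \omega_q=q_1\phi(k)+q_2\phi(d)+q_3\phi(p)+q_4\phi(d'),$$
$$\theta_q=K_q\cdot x+\omega_qt,\qquad\Omega_q=\phi(K_q)-\omega_q .$$
Call $q$ *nonresonant* if it is neither $0$ nor $\pm$ a beam. Separation of scales and the linear independence of $d,p$ give
$$|K_q|\gtrsim\lambda\qquad(0<|q|\le2J).\tag{4}$$

**Lemma 2.** If $q$ is nonresonant and $|q|\le J$, then $|\Omega_q|\gtrsim\lambda^3$.

*Proof.* We may assume $q_1\geq 0$. If $q_1\ge2$, then $|\Omega_q|\gtrsim M^3$.

Let $q_1=1$. If $q_3\neq0$, then (3) gives $\Omega_q=3q_3\langle k,k,p\rangle+O(J^3MN^2)$, and $\langle k,k,p\rangle\sim M^2N$. If $q_3=0$, then (3) gives
$$\Omega_q=\begin{cases}3(q_2+q_2^2)\langle k,d,d\rangle+o(MN^2),&q_2\notin\{0,-1\},\\
3(q_4+q_4^2)\langle k,d',d'\rangle+o(M\lambda^2),&q_2=0,\\
-6q_4\langle k,d,d'\rangle+o(MN\lambda),&q_2=-1.\end{cases}$$
The three brackets have sizes $MN^2$, $M\lambda^2$ and $MN\lambda$. Their coefficients vanish only for $q=k,r',r$.

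Let $q_1=0$, and write $q_2d+q_3p=ad+bg$. Then $\Omega_q=N^3Z(\tau_n)+O(J^3N^2\lambda)$, where
$$Z=(a^3-a)\phi(\mathbf d)+(b^3-b)\phi(\mathbf g)+3ab(b-a)\langle\mathbf d,\mathbf g,\mathbf g\rangle .$$
If $Z\not\equiv0$, Liouville's inequality gives $|Z(\tau_\infty)|\gtrsim J^{-18}$. Since $|\tau_n-\tau_\infty|\lesssim N/M$, we obtain $|\Omega_q|\gtrsim N^3J^{-18}$.

If $Z\equiv0$, then (2) forces $K=ad+bg\in\{0,\pm d,\pm g,\pm p\}$. For $K=0$ we have $\Omega_q=(q_4^3-q_4)\phi(d')$ with $|q_4|\ge2$. Otherwise $q_4\neq0$ and $\Omega_q=3q_4\langle K,K,d'\rangle+o(N^2\lambda)$, with $|\langle K,K,d'\rangle|\sim N^2\lambda$. ∎

## 3. Geometry

Define affine paths $x_j(t)$ with velocity $V_j$, recursively in $n$. At level $1$, let $x_{d'}(t)=tV_{d'}$. At higher levels, $x_{d'}$ is the path $x_d$ of the level below. The other paths are determined by
$$x_{r'}(3F)=x_k(3F)=x_{d'}(3F),\quad x_r(2F)=x_d(2F)=x_k(2F),\quad x_p(F)=x_d(F).$$
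Since $x_d(2F)=x_{d'}(3F)-FV_k$, induction shows:
$$\text{both coordinates of }x_d(t)\text{ and of }x_p(t)\text{ are positive and}\sim X\text{ for all }t\in[0,1].\tag{5}$$

Fix an even $\chi$ with $0\le\chi\le1$, with support $[-1,1]$, equal to $1$ on $[-\frac12,\frac12]$, and satisfying $|\chi^{(l)}|\le C^{l+1}l!^2$. Put
$$y=\mathbf e\cdot(x-x_p(t)),\qquad z=\mathbf n\cdot(x-x_p(t))=\mathbf n\cdot(x-x_d(t)),\qquad\Sigma=\{|z|\le w\}.$$
The pump and the two auxiliary waves have amplitudes
$$P=A\chi(y/L)\chi(z/w),\qquad R=\delta\chi\Big(\frac{|x-x_r(t)|}\ell\Big),\qquad R'=-\beta_*\delta\chi\Big(\frac{|x-x_{r'}(t)|}\ell\Big).$$
The number $\beta_*\sim1$ will be fixed in Lemma 7. Set
$$G=2\sqrt{\frac{\xi_d\xi_g}{c_dc_g}}\int_{-\infty}^yP\,dy',\qquad\Gamma=\log\frac\delta\sigma\sim N^\kappa,\qquad E=e^G,\qquad E_\infty=e^{\Gamma\chi(z/w)} .$$
We choose $A$ so that $E=E_\infty$ for $y\ge L$. Then
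$$A\sim N^{-1+\kappa+3\nu},\qquad\sigma\le\sigma E\le\sigma E_\infty\le\delta,\qquad E_\infty=1\text{ off }\Sigma .$$

Let $\mathbf v_j=(1,V_j)$. A space-time set is *$j$-invariant* if it is preserved by forward translation along $\mathbf v_j$. For large $C$, the set
$$\mathcal B=\{|x-x_k(t)|\le C(1+t)MN\}$$
is $j$-invariant for $j=r,k,r'$.

**Lemma 3.** There are closed sets $Q,Q'$ and closed $j$-invariant sets $S_j$, for $j=d,r,k,r',d'$, with the following properties.

(a) $\operatorname{supp}R\subset S_r$ and $\operatorname{supp}R'\subset S_{r'}$. For $j=r,k,r'$ we have $|x-x_j(t)|\lesssim\ell$ on $S_j$, and hence $S_j\subset\mathcal B$.

(b) $Q\subset S_d\cap S_r\cap S_k$, and any two of $\Sigma\cup S_d$, $S_r$, $S_k$ meet only in $Q$. On $Q$ we have $t=2F+o(F)$.

(c) Any two of $S_k,S_{r'},S_{d'}$ have intersection $Q'$, and $S_{d'}=Q'+\mathbb R_+\mathbf v_{d'}$. On $Q'$ we have $t=3F+o(F)$. A line of direction $\mathbf v_{d'}$ spends time $O(\ell/M^2)$ in $Q'$.

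(d) On $S_d$ we have $t\ge3F/2$ and $|x-x_d(t)|\ll X$. On $S_d\cap\Sigma$ we have $|x-x_d(t)|\lesssim\ell$, and hence $y>L$.

*Proof.* Write space-time points as $(2F,x_d(2F))+t_r\mathbf v_r+t_k\mathbf v_k+t_d\mathbf v_d$. The vector $V_k-V_r$ has components of opposite signs and size $MN$. The vectors $V_d-V_r$ and $V_d-V_k$ have positive components of size $M^2$, so they are uniformly transversal to it. Since
$$x-x_r(t)=t_k(V_k-V_r)+t_d(V_d-V_r),$$
we have $\operatorname{supp}R\subset\{|t_k|\le\vartheta,\ |t_d|\le\vartheta N/M\}$ with $\vartheta=C\ell/(MN)$.

The strip $\Sigma$ has the form $|t_r+\gamma t_k|\le\vartheta_1$, with $\gamma=1+o(1)$ and $\vartheta_1\ll\vartheta$. Define
$$Q=\{|t_r|\le2\vartheta,\ -\vartheta\le t_k\le3\vartheta,\ |t_d|\le\vartheta N/M\},$$
$$S_d=Q+\mathbb R_+\mathbf v_d,\qquad S_r=\operatorname{supp}R\cup(Q+\mathbb R_+\mathbf v_r),\qquad S_k^0=Q+\mathbb R_+\mathbf v_k .$$
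These satisfy (b) with $S_k^0$ in place of $S_k$. Property (d) follows from
$$x-x_d(t)=(t_r+t_k)(V_r-V_d)+t_k(V_k-V_r),$$
where the last term is $O(\ell)$ and $|\mathbf n\cdot(V_r-V_d)|\sim M^2$.

Next use the analogous coordinates for $r',k,d'$, centred at $(3F,x_k(3F))$. Put
$$Q'=\{|t_{r'}|,|t_k|\le C'\ell/(M\lambda),\ |t_{d'}|\le C'\ell/M^2\}.$$
Take $C'$ so large that $S_k^0\subset Q'+\mathbb R\mathbf v_k$ and $\operatorname{supp}R'\subset S_{r'}:=Q'+\mathbb R\mathbf v_{r'}$. Set $S_k=S_k^0\cup(Q'+\mathbb R_+\mathbf v_k)$ and $S_{d'}=Q'+\mathbb R_+\mathbf v_{d'}$. This gives (a) and (c).

The part added to $S_k^0$ has $t\ge5F/2$. At such times $x_k(t)$ is at distance $\gtrsim MNF\gg\ell$ from $x_r(t)$ and from $\Sigma\cup S_d$. So (b) remains true. ∎

The *output region* of level $n$ is $\mathcal O=\{t\ge4F,\ |x|\le\rho_-\}$. By (5), Lemma 3(d), and the bound $|x_k(t)|\gtrsim X$ for $t\ge4F$,
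$$(\Sigma\cup S_d)\cap\{|x|\le\rho_-\}=\emptyset,\qquad\mathcal B\cap\mathcal O=\emptyset.\tag{6}$$

Let $Y\subset\{|x|\le\rho\}$ be the $N^{3/2}$-neighbourhood of the union of the supports of $P(t),R(t),R'(t)$ over $t\le5F_+$. The next lemma says that level $n+1$ delivers its signal without touching these waves.

**Lemma 4.** The set $[0,5F_+]\times Y$ meets neither $\Sigma^+$ nor any $S_j^+$.

*Proof.* For $\Sigma^+$ and $S_d^+$, use (6). Let $x_*=x_d(3F_+)$. The line traced by $x_r^+$ contains $x_*+F_+(V_r^+-V_k^+)$. By transversality, its distance from $x_*$ is $\sim F_+M_+N_+\gg\rho$. This handles $S_r^+$.

Put $\pi(x)=d\cdot(x-x_*)/N$. By (3) at level $n+1$, both $V_k^+\cdot d$ and $V_{r'}^+\cdot d$ are $O(M_+N^2)$. So on $S_k^+\cup S_{r'}^+\cup S_{d'}^+$, for $t\le5F_+$,
$$|\pi(x)|\lesssim\ell_++N^2F_++|x-x_*|N/M_+ .\tag{7}$$
Here $\ell_++N^2F_+\ll N^2F$.

On the part of $Y$ near $P$, we have $x-x_*=Fc_d\mathbf e+o(N^2F)$. Thus $|\pi|\sim|x-x_*|\sim N^2F$.

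On the parts near $R$ and $R'$, the vector $x-x_*$ equals $-2FV_r$ and $-2FV_k$ respectively, up to a scalar factor $1+o(1)$ and an error $o(MNF)$. By (3), $|V_r\cdot d|\sim|V_k\cdot d|\sim MN^2$. Thus $|\pi|\sim MNF$ and $|x-x_*|\sim M^2F$.

In each case (7) fails. ∎

## 4. Construction of one level

We seek $U_n=\sum_{|q|\le J}a_qe^{i\theta_q}$, with $a_{-q}=\overline{a_q}$, that approximately solves
$$(\partial_t+\mathcal L)U_n=D(U_n^2+2B_nU_n),\qquad B_n=\sum_{|l|\le J}b_le^{il\theta_d}.\tag{8}$$
The background $B_n$ will be supplied by level $n+1$. Regard $b_l$ as the mode $ld$, and put $\Pi(a)=a*a+2a*b$, with convolution on $\mathbb Z^4$. The mode equations are
$$(\partial_t+V_{K_q}\cdot\nabla-i\Omega_q+\mathcal D_q)a_q=(i\xi_{K_q}+D)\Pi_q(a),\tag{9}$$
where $\mathcal D_q=3i(K_{q,1}\partial_1^2+K_{q,2}\partial_2^2)+\mathcal L$.

### 4.1. Weights

The following functions will bound the beam amplitudes:
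$$\begin{aligned}
&W_p=A1_{\operatorname{supp}P}+\sigma E_\infty,\qquad W_g=\sigma E,\qquad W_d=\sigma E+\delta^21_{S_d},\\
&W_r=\delta1_{S_r}+\sigma1_{\mathcal B},\qquad W_{r'}=\delta1_{S_{r'}}+\sigma1_{\mathcal B},\\
&W_k=\tfrac wM\delta^21_{S_k}+\sigma1_{\mathcal B},\qquad W_{d'}=\sigma'1_{S_{d'}}+\sigma .
\end{aligned}$$
Set $W_{-j}=W_j$ and $W_0(t,x)=\sup_{t'\le t}\max_jW_j(t',x)^2$. For nonresonant $q$ put
$$W_q=\sup\{\mu^{l-1}W_{j_1}\cdots W_{j_l}:\ q=\pm j_1\pm\dots\pm j_l,\ \ j_1,\dots,j_l\text{ beams}\}.$$
These definitions give $W_0\lesssim A^2$ and $W_qW_{-q}\le W_0$. If $q',q''\ne0$ and $q=q'+q''$ is nonresonant, they also give
$$W_{q'}W_{q''}\le\mu^{-1}W_q,\qquad W_q\le\mu^{|q|-1}.\tag{10}$$

Sources will be measured by $H_j=W_j$, except that
$$H_k=W_k+M\delta^21_{\Sigma\cap S_r},\qquad H_{d'}=W_{d'}+\lambda\tfrac wM\delta^31_{Q'} .$$

There are nine products $W_{j'}W_{j''}$ in which $\{j,j',j''\}$ is a triad. By Lemma 3, the four *principal* ones satisfy
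$$\begin{gathered}W_pW_g\lesssim AW_d,\qquad W_pW_d\lesssim AW_g,\\
W_rW_d\lesssim\delta^21_{\Sigma\cap S_r}+\delta^{1/2}W_k,\qquad W_kW_{r'}\lesssim\tfrac wM\delta^31_{Q'}+\delta W_{d'} .\end{gathered}\tag{11}$$
The second bound uses $S_d\cap\operatorname{supp}P=\emptyset$ and $E=E_\infty$ on $S_d$.

The other five products are $\lesssim\delta W_j$. Indeed,
$$W_dW_g\lesssim\delta\sigma E,\qquad W_k(W_r+W_d)\lesssim\delta^31_Q+\delta\sigma1_{\mathcal B},$$
$$W_{d'}(W_k+W_{r'})\lesssim\delta\sigma'1_{Q'}+\delta\sigma1_{\mathcal B}.$$
In all nine cases, therefore,
$$MW_{j'}W_{j''}\lesssim N^{3c}H_j,\qquad\mu W_{j'}W_{j''}\lesssim N^{-1/4}W_j .\tag{12}$$

**Lemma 5.** Suppose that $q'+q''=j$ is a beam and that $q'$ is nonresonant. Then $MW_{q'}W_{q''}\lesssim N^{3c-1/4}H_j$.

*Proof.* Note that $q''\ne0$. It suffices to bound $\mu^{l-2}W_{j_1}\cdots W_{j_l}$ when $j=\pm j_1\pm\dots\pm j_l$ and $l\ge3$.

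The beams are the seven edges of the pentagon with vertices $0,p,d,k,d'$, triangulated from $0$. Its triangles are the triads. The vertices are affinely independent in $\mathbb Z^4$. Hence the oriented edges $\pm j_1,\dots,\pm j_l$ split into cycles and a simple path joining the endpoints of $j$.

If the path has length $1$, at least two other factors remain, and the product is $\lesssim A^2W_j$. If it has length $2$, the product is $\lesssim AW_{j'}W_{j''}$ for a triad $\{j,j',j''\}$.

A longer path bounds, together with $j$, a triangulated polygon. So two consecutive edges of the path can be replaced by the third edge of their triangle. Repeating this until the length is $2$, and using the second inequality in (12), gives the bound $CN^{-1/4}W_{j'}W_{j''}$. The first inequality in (12) finishes the proof. ∎

### 4.2. Norms and backgrounds

Let $h_0=h/(C_0N^2)$ on $\mathcal O$ and $h_0=h/(C_0M^2)$ elsewhere. By (6), we can fix $C_0$ so that $h_0|V_j|\le h/4$ wherever $W_j\ne0$. For $I\le5J$ define, pointwise in $(t,x)$,
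$$[a]_I=\sum_{l=0}^I\frac1{l!}\max_{|\alpha|=l}h_0^{\alpha_0}h^{\alpha_1+\alpha_2}\big|\partial_t^{\alpha_0}\partial_1^{\alpha_1}\partial_2^{\alpha_2}a\big| .$$
Then
$$[ab]_I\le[a]_I[b]_I,\qquad[\partial_xa]_{I-1}\le\tfrac Ih[a]_I,\qquad[\partial_ta]_{I-1}\le\tfrac I{h_0}[a]_I .$$
Let $[a]'_I$ be the same expression with spatial derivatives only. Since $Jh\ll w$, the bounds on $\chi$ give
$$[P]'_I\le P+CN^{-\varepsilon}A1_{\operatorname{supp}P},\quad[P]_I\lesssim A1_{\operatorname{supp}P},\quad[R]_I\lesssim W_r,\quad[R']_I\lesssim W_{r'} .$$
For a family $a=(a_q)_{|q|\le J}$, let $\|a\|_I$ be the least constant such that $[a_q]_I\le\|a\|_IW_q$ everywhere, for all $q$.

A *background with parameter $\zeta$* is a smooth family $b_l=\overline{b_{-l}}$, $|l|\le J$, such that:

- **(B1)** It vanishes for $t\le4F_+$ and near $\mathcal O$.
- **(B2)** For $|x|\le\rho$, we have $[b_0]_{5J}\le A^2$ and $[b_l]_{5J}\le4\mu^{|l|-1}\sigma^{|l|}$ for $l\ne0$.
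- **(B3)** For $t\ge F/2$ and $|x-x_d(t)|\le N^{2-5\nu/2}$, we have $|b_1-\zeta\sigma|\le\eta\sigma$.

In particular, $[b_l]_{5J}\le4W_{ld}$ for $l\neq0$. Only the values of $b$ in $|x|\le\rho$ will matter, because every family $a$ below is supported in $|x|\lesssim M^2$.

### 4.3. The principal system

Define
$$(\Lambda a)_d=2i\xi_dP\overline{a_g},\quad(\Lambda a)_g=2i\xi_gP\overline{a_d},\quad(\Lambda a)_k=2i\xi_kRa_d,\quad(\Lambda a)_{d'}=2i\xi_{d'}R'a_k,$$
and $(\Lambda a)_j=0$ for the other beams. Consider
$$(\partial_t+V_j\cdot\nabla)a_j=(\Lambda a)_j+\mathcal F_j,\qquad a_j(0)=0.\tag{13}$$

Let $\mathcal F^0_g=2i\xi_gP\overline{b_1}$ and $\mathcal F_j^0=0$ otherwise. The *principal family* $a^0$ has $a_p^0=P$, $a_r^0=R$ and $a_{r'}^0=R'$. Its components $d,g,k,d'$ solve (13) with source $\mathcal F^0$. Its zero mode and nonresonant modes vanish.

**Lemma 6.** If $[\mathcal F_j]_I\le H_j$ for all beams, then the solution of (13) satisfies $[a_j]_I\lesssim W_j$, uniformly in $I\le5J$. Also $\|a^0\|_{5J}\lesssim1$.

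*Proof.* Let $\mathcal I_j$ denote integration along $\mathbf v_j$ from time $0$. Each $W_j$ is nondecreasing along $\mathbf v_j$, and a line of direction $\mathbf v_k$ spends time $O(w/M^2)$ in $\Sigma$. With Lemma 3(b),(c), this gives
$$\mathcal I_jH_j\lesssim W_j,\qquad h_0H_j\lesssim W_j .$$

We first estimate spatial derivatives. The beams $p,r,r'$ are immediate. For $d$ and $g$,
$$[a_d]_I'\le\mathcal I_d\big(2\xi_d[P]_I'[a_g]_I'+W_d\big),\qquad[a_g]_I'\le\mathcal I_g\big(2\xi_g[P]_I'[a_d]_I'+W_g\big).$$
With $\varpi=(\xi_gc_d/(\xi_dc_g))^{1/2}\sim1$, we have
$$c_d\partial_yE=2\xi_dP\varpi E,\qquad c_g\partial_y(\varpi E)=2\xi_gPE .$$
Moreover $W_d=W_g$ on $\operatorname{supp}P$, and $N^{1-\varepsilon}A\ll1$. Hence $Ce^{2t}(W_d,\varpi W_g)$ is a supersolution of this positive Volterra system, which proves the bound for $d,g$. The bounds for $k$ and then $d'$ follow from (11).

For $a^0$, apply the same comparison to $[a_d^0]'_I+4\sigma$ and $[a_g^0]'_I$.

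Finally, express $\partial_ta_j$ through the equation and use $h_0|V_j|\le h/4$. This gives
$$[a_j]_I\le[a_j]_I'+2h_0[(\Lambda a)_j+\mathcal F_j]_I .$$
The coupling between $d$ and $g$ is absorbed because $h_0NA\ll1$. The remaining terms are $\lesssim W_j$. ∎

**Lemma 7.** At points with $t\ge3F/2$ and $|x-x_d(t)|\lesssim\ell$,
$$a_d^0=\sigma\big(\cosh(\Gamma\chi(z/w))-1\big)(\zeta+O(\eta)).\tag{14}$$
One can choose $\beta_*\sim1$, independently of $b$ and $\zeta$, so that for $t\ge4F$
$$a_{d'}^0=\sigma'\big(\zeta\Phi(x-x_{d'}(t))+O(\eta)\big),\tag{15}$$
where $\Phi(0)=1$, $0\le\Phi\le3$ and $|\nabla\Phi|\lesssim1/\ell$.

*Proof.* Eliminating $a_g^0$ gives $a_d^0=\sum_{l\ge1}\mathcal K^lb_1$, where $\mathcal K=4\xi_d\xi_g\,\mathcal I_dP\,\mathcal I_gP$ is a positive operator.

Start at a point as in (14). The backward $d$-characteristic meets $\operatorname{supp}P$ only at times $F+O(L/N^2)$. Along both backward characteristics, $y$ decreases at rate $\sim N^2$. So only values of $b_1$ with $|t-F|\lesssim L/N^2$ and $|x-x_d(t)|\lesssim L$ contribute, and (B3) applies to them. On this domain of dependence $\mathcal K^l1=G^{2l}/(2l)!$. Positivity of $\mathcal K$ proves (14).

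The function $a_d^0$ is supported in $\Sigma$, and (14) applies on $\Sigma\cap\operatorname{supp}R$ by Lemma 3. On that set $|t-2F|\lesssim\ell/M^2$, so $|x_r(t)-x_k(t)|\lesssim\ell N/M\ll\eta\ell$. Integrating along $\mathbf v_k$ gives, for $t\ge5F/2$,
$$a_k^0=i\alpha_*\Big(\zeta\chi(|x-x_k(t)|/\ell)+O(\eta)1_{|x-x_k(t)|\le2\ell}\Big),$$
where
$$\alpha_*=\frac{2\xi_k\delta\sigma}{|\mathbf n\cdot(V_k-V_p)|}\int\big(\cosh(\Gamma\chi(z/w))-1\big)\,dz\sim\frac wM\delta^2 .$$

Now put
$$\Phi_0(x)=\int_{\mathbb R}\chi\Big(\frac{|x-t(V_k-V_{d'})|}\ell\Big)\chi\Big(\frac{|x-t(V_{r'}-V_{d'})|}\ell\Big)dt .$$
Then $\Phi_0(0)\sim\ell/M^2$, $\Phi_0\le3\Phi_0(0)$ and $|\nabla\Phi_0|\lesssim M^{-2}$. The product $R'a_k^0$ is supported in $Q'$. Integrating it along $\mathbf v_{d'}$ gives (15), with
$$\Phi=\frac{\Phi_0}{\Phi_0(0)},\qquad\beta_*=\frac{\sigma'}{2\xi_{d'}\alpha_*\delta\,\Phi_0(0)}\sim1 .\qquad∎$$

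### 4.4. Correction to high order

**Proposition 8.** For every background there is a smooth family $a$ with $\|a-a^0\|_{2J}\le N^{-\varepsilon}$ such that:

(a) $U_n$ is supported in $|x|<\rho$, and $\operatorname{supp}U_n(t)\subset Y$ for $t\le4F_++1/N$.

(b) $U_n(0)$ is independent of the background. It is supported in the union of the supports of $P(0),R(0),R'(0)$.

(c) The error in (8) and its spatial derivatives up to order $5$ are bounded by $N^C2^{-J}$.

*Proof.* Define a map $\mathcal T$ on families as follows. For beams, $(\mathcal Ta)_j-a_j^0$ solves (13) with source
$$\mathcal N_j(a)=(i\xi_j+D)\Pi_j(a)-\mathcal D_ja_j-(\Lambda a)_j-\mathcal F_j^0 .$$
For the zero mode and for nonresonant $|q|\le J$, put
$$(\mathcal Ta)_0=\int_0^t\big(D\Pi_0(a)-\mathcal La_0\big)dt',$$
$$(\mathcal Ta)_q=\frac1{i\Omega_q}\Big((\partial_t+V_{K_q}\cdot\nabla+\mathcal D_q)a_q-(i\xi_{K_q}+D)\Pi_q(a)\Big).$$
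The modes $-j$ are defined by conjugation. A fixed point would solve (9) for $|q|\le J$.

We claim that, whenever $\|a-a^0\|_I$ and $\|\tilde a-a^0\|_I$ are at most $N^{-\varepsilon}$,
$$\|\mathcal Ta^0-a^0\|_{5J-3}\lesssim N^{-3\varepsilon/2},\qquad\|\mathcal Ta-\mathcal T\tilde a\|_{I-3}\lesssim N^{-\varepsilon/2}\|a-\tilde a\|_I .\tag{16}$$
Each convolution has $O(J^4)$ terms. Relative to $H_j$, the terms of $\mathcal N_j$ carry the following factors.

- The term $\mathcal D_ja_j$ carries $MJ^2/h^2\ll N^{-3\varepsilon/2}$.
- Products with a nonresonant mode carry $J^4N^{3c-1/4}$, by Lemma 5.
- Products with $a_0$ or $b_0$ carry $MA^2$.
- The five nonprincipal triad products, and $a_rb_1$, carry $M\delta$.
- Principal products on which $D$ acts carry $N^{3c}J/(Mh)$, by (12).

All these factors are $\lesssim N^{-3\varepsilon/2}$. After subtraction of $\Lambda a+\mathcal F^0$, each remaining principal product contains a factor $a_p-P$, $a_r-R$ or $\overline{a_{r'}}-R'$. It therefore vanishes at $a^0$, and by (12) it has Lipschitz constant $O(N^{3c-\varepsilon})$. Lemma 6 now gives (16) for the beams.

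For the zero mode the factor is $J^5/h$, since $W_0$ is nondecreasing in $t$. For nonresonant modes, Lemma 2 and (10) give the factor
$$\lambda^{-3}\big(J^3M^2/h+J^5M/\mu\big)\ll N^{-1}.$$
This proves (16).

Put $a^l=\mathcal T^la^0$. By induction,
$$\|a^l-a^{l-1}\|_{5J-3l}\le2^{-l}N^{-\varepsilon}\qquad(1\le l\le J).$$
Take $a=a^J$. For $|q|\le J$, the error in (9) is a difference of the expressions above, evaluated at $a^J$ and at $a^{J-1}$. For $J<|q|\le2J$, it is bounded by $N^C\mu^{J-2}$, by (10). This proves (c).

All the operations are causal, and they enlarge supports at speed $O(M^2)$. For $t\le4F_+$ the background vanishes, so the iterates do not depend on it. For such $t$, induction shows that a mode $q\ne0$ vanishes at $(t,x)$ unless $q$ lies in the group generated by those of $p,r,r'$ whose amplitudes $P,R,R'$ contain $(t,x)$ in their support. Here we use that $p,r,r'$ are independent in $\mathbb Z^4$ and generate no other beam. The zero mode is confined to the region swept out by these supports up to time $t$. Since $M^2/N\ll N^{3/2}$, (a) and (b) follow. ∎

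## 5. Joining the levels

Fix $m$ and $\zeta$. We construct the levels in the order $m+1,m,\dots,1$.

At the top level $m+1$, take $P=R=R'=0$ and $b=0$, and use only one beam:
$$a^0_{d'}=\zeta\sigma'\chi(|x-x_{d'}(t)|/\ell),\qquad W_{d'}=\sigma'1_{|x-x_{d'}(t)|\le\ell} .$$
The other beam weights are zero. The iteration of Proposition 8 applies, now without triad terms. It gives $U_{m+1}$, supported in $|x|<\rho$, with $\|a-a^0\|_{2J}\le N^{-\varepsilon}$ and property (c). Formula (15) holds with $\Phi=\chi(|\cdot|/\ell)$.

Let $0\le\Theta\le1$ satisfy the same derivative bounds as $\chi$, with $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. Given level $n+1$, define
$$b_l=\Theta\big(N(t-4F_+)\big)\,\Theta\big(\bar x/\rho_--2\big)\,a^+_{ld'_+},\qquad|l|\le J .$$
Recall that $d'_+=d$ and $\sigma'_+=\sigma$.

**Lemma 9.** This is a background with parameter $\zeta$.

*Proof.* (B1) is clear. For (B2) we need only consider points of $\mathcal O_+\setminus\mathcal O$. Since $M\ge N_+$, both derivative scales of level $n$ are at most $N^{-c/2}$ times those of level $n+1$ at these points. Also $5J\le2J_+$. Hence
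$$[a]_{5J}\le|a|+N^{-c/2}[a]^+_{2J_+} .$$
The two cutoffs have $[\,\cdot\,]_{5J}\le1+o(1)$. Together with (15), this proves (B2) for $l=\pm1$.

On $\mathcal O_+$ the weights of $r,k,r'$ at level $n+1$ vanish, by (6). A representation of $ld'_+$ with nonzero weight therefore contains at least $|l|$ copies of $\pm d'_+$. So
$$W^+_{ld'_+}\le\mu_+^{|l|-1}(2\sigma)^{|l|}.$$
Since $\mu_+\ll\mu$, this gives (B2) for $|l|\ge2$. For $l=0$, use $W_0^+\lesssim\delta_+^2$ on $|x|\le\rho$.

In the region of (B3), both cutoffs equal $1$ by (5). As $\ell_+=N^{2-2\nu}$, formula (15) gives
$$|b_1/\sigma-\zeta|\lesssim N^{-\nu/2}+\eta_++N_+^{-\varepsilon}\ll\eta .\qquad∎$$

The recursion therefore continues to level $1$, with constants independent of $m$ and $\zeta$. Put $U=\sum_{n\le m+1}U_n$.

**Sizes.** The weights give $\|U_n\|_{C^7_{t,x}}\le N^C$ and
$$|U_n|\lesssim A,\qquad|\nabla U_n|\lesssim N^{\kappa+3\nu},\qquad|\partial_x^\alpha U_n|\lesssim N^{-1}\ \text{ off }\operatorname{supp}P\quad(|\alpha|\le6).\tag{17}$$
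They also give
$$\sup_t\|U_n(t)\|_{H^s}\lesssim N^{-\varepsilon/2}.\tag{18}$$
To see this, discard terms of size $N^C\delta$. The pump modes contribute
$$CN^sA(Lw)^{1/2}\lesssim N^{s+1/4+\varepsilon+\kappa+3\nu/2}\le N^{-\varepsilon}.$$
This is where $s<-1/4$ is used. The zero mode contributes $CN^{-\varepsilon}A^2N^2$, because $a_0^0=0$ and the pump sweeps out an area $O(N^4)$. The nonresonant modes contribute $CJ^4A^2(Lw)^{1/2}$.

**The weight.** Fix a smooth nondecreasing function $\Psi\ge1$ of $\bar x$, constant for $\bar x\le0$, with
$$\Psi=\bar x^{(\kappa+4\nu)/(2+4c-\nu)}\qquad(\bar x\ge2).$$
Its derivatives are bounded. Moreover,
$$\Psi\sim N^{\kappa+4\nu}\ \text{ where }\bar x\sim X,\qquad\Psi\lesssim N^{\kappa+5\nu}\ \text{ where }\bar x\le3\rho .\tag{19}$$
By (5), the first region contains the pump at all times.

**Lemma 10.** We have $(\partial_t+\mathcal L)U-D(U^2)=\sum_n\mathcal R_n$, where $\mathcal R_n$ is supported in $|x|\le\rho_n$ and
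$$\sup_t\sum_{|\alpha|\le5}\|e^{7\Psi}\partial_x^\alpha\mathcal R_n\|_{L^2}\le N_n^{-1}.$$

*Proof.* Let $\mathcal R_n$ be the error in (8) minus
$$2D\Big(U_n\Big(U_{n+1}-B_n+\sum_{l\ge n+2}U_l\Big)\Big),$$
with $U_l=0$ for $l>m+1$. By (19), $e^{7\Psi}\le\exp(CN^{\kappa+5\nu})$ on the support. So terms of size $N^C2^{-J}$ are acceptable. So are terms of size $N^C\exp(-N_+^\kappa/2)$, since $N_+^\kappa=N^{\kappa+10\nu}$.

This covers the error in (8). For $l\ge n+1$, (6) shows that $U_l$ and its derivatives up to order $6$ are $O(N_l^C\delta_l)$ on $|x|\le\rho$. This covers all $l\ge n+2$.

It remains to bound $U_{n+1}-B_n$, with six derivatives, on $\operatorname{supp}U_n$. There are three cases.

- Suppose $t\le4F_++1/N$. By Proposition 8(a) and Lemma 4, all weights of level $n+1$ are at most $\sigma_+$. The bound is $N^C\sigma_+$.
- Suppose $t\ge4F_++1/N$ and $\bar x\ge3\rho_-$. Both cutoffs equal $1$. By (6), modes outside $\mathbb Zd'_+$ have weight at most $\sigma_+$. The modes $ld'_+$ with $|l|>J$ have weight at most $2^{-J}$.
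- Suppose $\bar x\le3\rho_-$. The bound is $N^C\delta_+=N^C\exp(-N^\kappa)$. This suffices, because here $\Psi\lesssim\lambda^{\kappa+5\nu}\ll N^\kappa$. ∎

## 6. Proof of the theorem

### The data

Put
$$f_m=\sum_{n\le m}U_n(0),\qquad\psi_m^\zeta=U_{m+1}(0).$$
By Proposition 8(b), the summands of $f_m$ depend on neither $m$ nor $\zeta$, and their supports tend to infinity. By (17) and (18), $f_m$ converges in $H^s\cap L^\infty$ to a smooth $f$ with $\|f\|_{H^s}\lesssim N_0^{-\varepsilon/2}$.

For large $m$, each fixed Schwartz seminorm of $\psi_m^\zeta$ is $O(N_{m+1}^C\sigma'_{m+1})$. Hence $\psi_m^\zeta\to0$ in the Schwartz space.

### Exact solutions

The solution $u_m^\zeta$ is global and lies in every $H^k$, by [F]. The remainder $v=u_m^\zeta-U$ solves
$$(\partial_t+\mathcal L)v=D(2Uv+v^2)-\sum_n\mathcal R_n,\qquad v(0)=u_0 .$$
By (17) and (19),
$$|U|\lesssim1,\qquad|\nabla U|\lesssim1+N_0^{-\nu}\Psi,\qquad|\partial_x^\alpha U|\lesssim e^\Psi\quad(|\alpha|\le6).\tag{20}$$
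To justify integration by parts, modify $\Psi$ for $\bar x>3\rho_{m+1}$ so that it is bounded and nondecreasing, with the same derivative bounds. Define
$$\mathcal E=\sum_{|\alpha|\le5}\int\gamma_{|\alpha|}^2\,|\partial_x^\alpha v|^2dx,\qquad\gamma_l=e^{(7-l-t)\Psi}.$$
We estimate the contributions to $\mathcal E'$.

*The weights.* They contribute $-2\sum\int\Psi\gamma_{|\alpha|}^2|\partial^\alpha v|^2$.

*Dispersion.* Kato's identity reads
$$-2\int\gamma^2\varphi\,\partial_j^3\varphi=-3\int\partial_j(\gamma^2)(\partial_j\varphi)^2+\int\partial_j^3(\gamma^2)\varphi^2\qquad(j=1,2).$$
The weights are nondecreasing in both variables, so $\mathcal L$ contributes at most $C\mathcal E$.

*Terms containing $U$.* Integrate the transport term by parts. Terms with at most one derivative on $U$ are then bounded by
$$C\sum\int(1+|\nabla U|)\gamma_{|\alpha|}^2|\partial^\alpha v|^2 .$$
By (20), they are absorbed by the negative term above and by $C\mathcal E$. A term with at least two derivatives on $U$ has at most $|\alpha|-1$ derivatives on $v$. It is bounded by $C\mathcal E$, because $e^\Psi\gamma_l=\gamma_{l-1}$.

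*Cubic terms.* After the same integration by parts, one factor has at most three derivatives, and its $L^\infty$ norm is $\lesssim\|v\|_{H^5}$. These terms are $O(\mathcal E^{3/2})$.

With Lemma 10 we obtain
$$\mathcal E'\le C\big(\mathcal E+\mathcal E^{3/2}+N_0^{-2}\big).$$
Thus $\mathcal E\le C(u_0)$ on an interval $[0,T]$ independent of $m$ and $\zeta$. If $u_0=0$ and $N_0$ is large, we can take $T=1$.

### Compactness

The remainders $v$ are bounded in $L^\infty_tH^5$. By (20) and the weighted bound, $\partial_tv$ is bounded in $L^\infty_tL^2$.

For large $\varsigma$ let $\varphi_\varsigma=1-\chi(|x|/(2\varsigma))$. The equation gives
$$\frac d{dt}\int\varphi_\varsigma v^2\lesssim_{u_0}\frac1\varsigma+\sup_{|x|\ge\varsigma}e^{-2\Psi}|\nabla U|+\sum_{\rho_n\ge\varsigma}N_n^{-1}.$$
By (17) and (19), the right side tends to $0$ as $\varsigma\to\infty$, uniformly in $m$. So the remainders are precompact in $C([0,T];L^2)$. By interpolation they are precompact in $C([0,T];H^{9/2})$, and $H^{9/2}\subset C^3$.

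For fixed $n$, the functions $U_n$ have fixed compact support and are bounded in $C^7$ uniformly in $m$. By (17) and (18), the tails of $\sum U_n$ are uniformly small in $H^s$, in $L^\infty$, and locally in $C^3_x$.

Hence a subsequence of $u_m^\zeta$ converges in $C([0,T];H^s\cap L^\infty)$, and locally uniformly together with three spatial derivatives. Its limit $u^\zeta$ is a bounded classical solution with datum $u_0+f$. This proves part 1.

### The limits are distinct

Let $\chi_n$ be the multiple of $\chi(2|x-x_d(2F)|/w)$ with integral $1$. For $2F_n\le T$ define
$$\mathcal M_n(u)=\frac2\delta\int u(2F,x)\,e^{-i\theta_d(2F,x)}\chi_n(x)\,dx .$$
We evaluate this on $u_m^\zeta$ for $m\ge n$.

On $\operatorname{supp}\chi_n$ we have $\chi(z/w)=1$. Since $\sigma e^\Gamma=\delta$, (14) and Proposition 8 show that the mode $d$ of $U_n$ contributes $\zeta+O(\eta)$. All other contributions tend to $0$ as $n\to\infty$:

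- Each other mode of $U_n$ contributes $O(2^{-J}/\delta)$, by (4) and $J$ integrations by parts. There are $O(J^4)$ such modes.
- The lower levels vanish on $\operatorname{supp}\chi_n$, since $\rho_-\ll X$.
- The higher levels contribute $O(N^C\delta_+/\delta)$.
- The remainder $v$ contributes $O_{u_0}\big(\delta^{-1}\exp(-N^{\kappa+4\nu}/C)\big)$, by (19) and the bound on $\mathcal E$.

These bounds are uniform in $m\ge n$. Letting $m\to\infty$ and then $n\to\infty$ gives
$$\lim_{n\to\infty}\mathcal M_n(u^\zeta)=\zeta .$$
So if $\zeta\ne\zeta'$, then $u^\zeta(2F_n)\ne u^{\zeta'}(2F_n)$ for all large $n$. Since $F_n\to0$, part 2 follows. ∎
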